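# Absence of a metallic phase in a strong, spatially smooth random magnetic field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study two-dimensional lattice electrons in the spatially correlated random magnetic field for which Sheng and Weng reported a metal-insulator transition. If the site potential has a Lorentzian component, however narrow, we prove that all states are exponentially localized once the flux varies slowly enough in space. The field need not be weak: the rms flux per plaquette may grow as $\lambda_f/(\ln\lambda_f)^{3/2}$ with the correlation length $\lambda_f$. The localization length is at most a power of $\lambda_f$, and the conductance decays exponentially at every Fermi energy. The zero lines of the field, often regarded as carriers of extended states, act here as insulating walls.

---

Whether a random magnetic field (RMF) of zero mean can support a two-dimensional metal is a long-standing question, which arises for example in the half-filled Landau level [1]. Sheng and Weng [2] found numerically a two-branch scaling of the conductance for spatially correlated fluxes, with a metallic branch that strengthens as the correlation length grows. Nguyen [3] attributed extended states to the percolating zero lines of the field, whereas Potempa and Schweitzer [4] found only localized states when site disorder is present. The sigma model [5] and a network model for smooth fields [6] also point to localization, while a topological argument points the other way [7]. The rigorous localization results known to us for an RMF concern spectral edges [8] or strong potential disorder [9]. Recently, pure point spectrum was proved at every disorder strength for the planar Anderson model in zero field [10]. That proof relies on a symmetric scattering matrix, a property which a magnetic field destroys.

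In this paper we prove localization at all energies, and at arbitrarily weak potential disorder, for an RMF that is strong but smooth. Near its zero lines such a field is weak across a wide strip, and this strip is an insulator. Because the field is symmetric under a change of sign, the strips enclose every region of strong field. We therefore need no information about transport inside those regions, which may be in quantum Hall states or at transitions between them.

The Hamiltonian and the plaquette flux are those of Ref. [2]:

$$H=-\sum_{\langle ij\rangle}e^{ia_{ij}}c_i^+c_j+\sum_i w_i\,c_i^+c_i, \tag{1}$$

$$\phi(k)=\frac{4h_0}{\lambda_f^2}\sum_i f_i\,e^{-|R_k-R_i|^2/\lambda_f^2}. \tag{2}$$

The $f_i$ are uniform on $(-1,1)$. We take $w_i=u_i+\varepsilon\eta_i$, where $u_i$ is uniform on $[-W,W]$ and $\eta_i$ has density $1/[\pi(1+\eta^2)]$. All these variables are independent. The term $\varepsilon\eta_i$ is our only change to the model.

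From now on $|x|$ is the maximum norm, $\Lambda_L(x)=\{y:|y-x|\le L\}$ and $\Lambda_L=\Lambda_L(0)$. Plaquettes are labeled by their lower left corners. The symbols $\mathbb E$ and $\mathbb E_f$ denote averages over the potential and over the field.

**Theorem.** *There is a universal constant $p$ with the following property. For every $W\ge0$ and $\varepsilon>0$ there are $c_*,C>0$ such that, whenever $\lambda_f\ge1$ and*

$$0<h_0\le c_*\,\frac{\lambda_f^2}{(\ln 2\lambda_f)^{3/2}}, \tag{3}$$

*one has, with some $\xi\le C\lambda_f^{\,p}$,*

$$\mathbb E_f\mathbb E\,\big|\langle y|(H-z)^{-1}|x\rangle\big|^{1/2}\le Ce^{-|x-y|/\xi} \tag{4}$$

*for all sites $x,y$ and all $z$ with $\operatorname{Im}z>0$. Almost surely $H$ has pure point spectrum with exponentially decaying eigenfunctions, and dynamical localization holds on every bounded energy interval. At every Fermi energy, the mean Landauer conductance of the Corbino sample $\Lambda_{2L}\setminus\Lambda_L$, with the leads defined below, is at most $C\xi^4e^{-L/2\xi}\,e^2/h$.*

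For large $\lambda_f$ the rms flux is about $2.9\,h_0/\lambda_f$, and its change between neighboring plaquettes is of order $h_0/\lambda_f^2$. Thus (3) restricts the gradient of the field. It admits any fixed rms flux at large $\lambda_f$. It also admits fields so strong that each flux becomes uniformly distributed modulo $2\pi$.

We work with scattering matrices, as in Ref. [10]; see also Ref. [11]. Fix a real energy $E$ and an arbitrary field. Given a finite set $D$, call its sites *closed* and all other sites *open*. At each open site replace $\varepsilon\eta_x$ by $-i\varepsilon$, which describes an attached lead. Let $\mathcal L^D$ be $H-E$ after this replacement, let $G^D$ be its inverse, and let $g^D$ be the restriction of $\varepsilon G^D$ to the open sites. The inverse exists almost surely, because $\mathcal L^D$ is a finite-rank perturbation of the invertible $\mathcal L^\emptyset$, and a null vector would be an eigenvector of $H$ supported in $D$.

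The Ward identities $G-G^*=2i\varepsilon G^*1_{D^c}G=2i\varepsilon G1_{D^c}G^*$ show that $S^D=1+2ig^D$ is unitary. In particular, $g^D$ is a contraction. We put $T^D_{xy}=|S^D_{xy}|^2$, with $T^D_{xy}=0$ if either site is closed. The Corbino conductance is $e^2/h$ times the total transmission from the inner to the outer open sites when $D=\Lambda_{2L}\setminus\Lambda_L$.

Below, $g_{YX}$ is the block with rows in $Y$ and columns in $X$, and $\|\cdot\|$ is the Hilbert-Schmidt norm. The boundary $\partial\Lambda$ consists of both endpoints of all bonds leaving $\Lambda$. Constants $C,c$ depend only on $W$ and $\varepsilon$. We need four facts, each valid in any field.

*(i) Closing.* Let $\Delta$ be a finite set of open sites. Write $S^D=\begin{pmatrix}A&t\\t'&r\end{pmatrix}$, with $r$ acting on $\Delta$. The Woodbury formula gives

$$S^{D\cup\Delta}=S_Z:=A+tZ(1-rZ)^{-1}t',\qquad Z=\operatorname{diag}\frac{\eta_x+i}{\eta_x-i}. \tag{5}$$

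The entries of $Z$ are independent uniform phases, so $\zeta Z$ has the same law as $Z$ when $|\zeta|=1$. The function $S_{\zeta Z}$ is rational in $\zeta$, analytic for $|\zeta|<1$ and bounded on the circle. It therefore has no pole in the closed disc. For finite sets $X,Y$ that remain open, the submean inequality gives

$$\mathbb E\|g^D_{YX}\|^{1/2}\le\mathbb E\|g^{D\cup\Delta}_{YX}\|^{1/2}. \tag{6}$$

*(ii) Screening.* Let $d_D(x,y)$ be the least number of bonds with two open ends on a lattice path from $x$ to $y$. With $4(e^\mu-1)=\varepsilon/2$,

$$|g^D_{xy}|\le2e^{-\mu d_D(x,y)}. \tag{7}$$

This is the Combes-Thomas argument. Conjugate $\mathcal L^D$ by $e^{\mu\omega}$, where $\omega=\min\{d_D(x,\cdot),d_D(x,y)\}$. This adds a term supported on the open sites with operator norm at most $\varepsilon/2$. By the resolvent identity, the conjugated $g^D$ has operator norm at most 2.

*(iii) Cutting.* Let $\mathcal L,\mathcal L'$ be two operators of the above type that coincide on $\Lambda\times\Lambda$. Suppose $B=\partial\Lambda$ is finite and open in both. Then $J=\mathcal L1_\Lambda-1_\Lambda\mathcal L'$ is supported on $B\times B$ and has operator norm at most 4. Moreover,

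$$G1_\Lambda=1_\Lambda G'-GJG'. \tag{8}$$

For finite open sets $X\subset\Lambda$ and $Y\subset\Lambda^c$ it follows, with $C_0=1+4/\varepsilon$, that

$$\|g_{BX}\|\le C_0\|g'_{BX}\|,\qquad \|g_{YX}\|\le C_0\|g_{YB}\|\,\|g'_{BX}\|. \tag{9}$$

The transposed relations hold as well.

*(iv) Factorization.* For finite $\Lambda$, and $B,X,Y$ placed as above with $X,Y$ open,

$$\mathbb E\|g^D_{YX}\|^{1/2}\le C_1\,\mathbb E\|g^{D_{\rm out}}_{YB}\|^{1/2}\;\mathbb E\|g^{D_{\rm in}}_{BX}\|^{1/2}. \tag{10}$$

Here $B$ may meet $D$, and we have set $D_{\rm in}=(D\cap\Lambda)\setminus B$ and $D_{\rm out}=D\setminus(\Lambda\cup B)$. The constant $C_1$ does not depend on any of the sets.

To prove (10), we use the following bound [10,12] for a contraction $M$:

$$\int\frac{d\theta}{2\pi}\,\|U(1-e^{i\theta}M)^{-1}V\|^{1/2}\le C\,(\|U\|\,\|V\|)^{1/2}.$$

For a unit vector $e$, the function $\langle e,(1-\zeta M)^{-1}e\rangle$ has positive real part and equals 1 at $\zeta=0$. The mean of the square root of its modulus is thus at most $\sqrt2$. Polarization gives the bound when $U$ is a row and $V$ is a column. The general case follows by testing on independent standard Gaussian vectors $\gamma,\gamma'$, since the mean of $|\langle\gamma,N\gamma'\rangle|^{1/2}$ is comparable to $\|N\|^{1/2}$ for every matrix $N$.

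Now put $\hat g=g^{D\setminus B}$ and close $D\cap B$ using (5). The average of $\|g^D_{YX}\|^{1/2}$ over these phases is at most

$$\|\hat g_{YX}\|^{1/2}+C(\|\hat g_{YB}\|\,\|\hat g_{BX}\|)^{1/2}.$$

Let $g'$ be $g^{D_{\rm in}}$ with $u$ set to zero outside $\Lambda$, and let $g''$ be $g^{D_{\rm out}}$ with $u$ set to zero inside $\Lambda$. By (9), the last display is at most $C(\|g''_{YB}\|\,\|g'_{BX}\|)^{1/2}$. The two factors are independent. Another use of (9) restores $u$ in each of them, which proves (10).

We first apply these tools at zero field, where the insulating walls originate. The strategy of this preliminary step is that of Ref. [10]: an energy comparison, an adaptive change of voltages, a logarithmic profile and an analytic test function. We give a complete version because our potential is different, and because we need bounds uniform in $E$ and $D$.

With all $a_{ij}=0$, the matrix $S^D$ is symmetric. For real voltages $v$ define

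$$Q^D(v)=\tfrac12\sum_{x,y}T^D_{xy}(v_x-v_y)^2.$$

By (5), closing one site $a$ changes $T_{xy}$ on average into $T_{xy}+T_{xa}T_{ay}/(1-T_{aa})$. The mean change of $Q$ is therefore

$$-\frac{\big[\sum_xT_{ax}(v_x-v_a)\big]^2}{1-T_{aa}}\le0, \tag{11}$$

and there is no change if $T_{aa}=1$. The voltages may depend on the potentials at sites already closed. For deterministic $v$ of finite support, (11) and (7) give

$$\mathbb E\,Q^D(v)\le \mathbb E\,Q^\emptyset(v)\le C\sum_{\langle xy\rangle}(v_x-v_y)^2. \tag{12}$$

For a uniform electric field and a finitely supported correction $h$, we use the subtracted energy

$$\mathcal U^D(h)=\tfrac12\sum_{x,y}\Big[T^D_{xy}(x_1+h_x-y_1-h_y)^2-T^\emptyset_{xy}(x_1-y_1)^2\Big].$$

Apply (7) and (8) to the exterior of a box around $D$. They show that $T^D_{xy}-T^\emptyset_{xy}$ decays exponentially in the distances of $x$ and $y$ from that box, so the sum converges. The function $\mathcal E(D)=\mathbb E\,\mathcal U^D(0)$ is translation invariant, and by (11) it decreases as $D$ grows. For a square of side $s$ it lies between $-Cs^2$ and 0. Let $e_*$ be the lower limit of $\mathcal E/s^2$ for such squares as $s\to\infty$.

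Fix a large integer $N$ and put $\Omega=\Lambda_{2N^2n}$. Let $D_0\subset\Omega$ consist of the sites whose two coordinates are both farther than $\sqrt n$ from $n\mathbb Z$. This set is a union of $16N^4$ square cells separated by open corridors. Let $n\to\infty$ along a sequence for which the cell side realizes $e_*$.

The energies of the cells add, up to $o(1)$. To see this, let $K$ be a cell nearest to $x$. Apply (7) and the transpose of (8), cutting just outside the other cells. Row $x$ of $T^{D_0}$ then agrees with that of $T^K$, and for every other cell $K'$, row $x$ of $T^{K'}$ agrees with that of $T^\emptyset$. The errors are bounded by a power of $n$ times $e^{-\mu\sqrt n}$. Pairs with a site farther than $n$ from $\Omega$ contribute $o(1)$. By the definition of $e_*$ we obtain

$$\mathcal E(D_0)\le\mathcal E(\Omega)+o(n^2). \tag{13}$$

Let $P=\partial\Lambda_n\cup\partial\Lambda_{2n}$, which lies in the corridors. Set $D_1=\Omega\setminus P$ and $h_x=x_11_P(x)$. With $F$ denoting multiplication by $x_1$,

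$$\mathcal U^{D_1}(\tau h)=\mathcal U^{D_1}(0)+2\tau I+\tau^2Q^{D_1}(h),$$

$$I=\operatorname{Tr}\,1_PF\big(F-S^{D_1}F\,S^{D_1*}\big).$$

On the open sites, $h$ agrees with a function of bounded gradient supported in $\Lambda_{4n}$. Hence $\mathbb E\,Q^{D_1}(h)\le Cn^2$ by (12). Choose $\tau=-\delta\operatorname{sgn}I$ with $\delta>0$ and then close $P$, after which $h$ plays no role. Since $D_0\subset D_1$, (11) gives

$$\mathcal E(\Omega)\le\mathcal E(D_0)-2\delta\,\mathbb E|I|+C\delta^2n^2.$$

As $\delta$ is arbitrary, (13) implies

$$\mathbb E|I|=o(n^2). \tag{14}$$

Next, open the ring $\Delta=\{Nn\le|x|\le2Nn\}$ and put $D_2=D_1\setminus\Delta$. Use the blocks of (5) for $S^{D_2}$, and let $\kappa=\|t\|^2=\|t'\|^2$. In (12) take $v=1$ on $\Delta$ and $v=0$ on $\Lambda_{3n}\cup\Omega^c$, with logarithmic interpolation. In two dimensions this gives

$$\mathbb E\,\kappa\le C/\ln N. \tag{15}$$

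Define $S_Z^\sharp=A^*+t'^*(Z-r^*)^{-1}t^*$ and

$$\Phi(Z)=\frac{\det(Z-r^*)}{\det(1-rZ)}\,\operatorname{Tr}\,1_PF\big(F-S_ZFS_Z^\sharp\big).$$

For unitary $Z$ we have $S_Z^\sharp=S_Z^*$, and the prefactor has modulus one. Thus $|\Phi(Z)|=|I|$, which is bounded at fixed $n$ by (7). The numerator cancels the poles of $S_Z^\sharp$, so $\Phi(\zeta Z)$ is rational and analytic in the closed disc. The submean inequality and (14) give $\mathbb E|\Phi(0)|=o(n^2)$.

We evaluate $\Phi(0)$ on the event $\kappa\le1/4$. Since $r^*r=1-t^*t$, we have $|\det r|\ge1/2$, and $S_0^\sharp-A^*$ has trace norm at most $2\kappa$. By (7), the open ring makes the entries of $A$ between $P$ and $\Omega^c$ exponentially small in $n$, even when summed against $F$. The trace at $Z=0$ therefore equals

$$\sum_{x\in P}x_1^2-\sum_{x,y\in P}T^{D_2}_{xy}\,x_1y_1+O(\kappa n^2)+o(1),$$

with an absolute constant in the $O$ term. Since $T^{D_2}$ is symmetric with row sums at most one,

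$$\tfrac12\sum_{x,y\in P}T^{D_2}_{xy}(x_1-y_1)^2\le2|\Phi(0)|+C\kappa n^2+o(1). \tag{16}$$

By lattice symmetry, the corresponding bound holds for the second coordinate.

Let $\mathcal T$ be the total transmission of $S^{D_2}$ from $\partial\Lambda_n$ to $\partial\Lambda_{2n}$. These sets are $n-1$ apart. By (15) and (16), the mean of $\mathcal T1_{\kappa\le1/4}$ is at most $C/\ln N+o(1)$. The complementary event has probability at most $C/\ln N$, and $\mathbb E\,\mathcal T\le C$ by (12). Hölder's inequality now gives

$$\mathbb E\,\mathcal T^{1/4}\le C(\ln N)^{-1/4}+o(1).$$

By (6), this bound passes to every closed set contained in $\Lambda_{2n}\setminus P$. Apply (10) with $\Lambda=\Lambda_n$ and $Y=\partial\Lambda_{2n}$, and bound its inner factor by (12). Since $N$ is arbitrary, we conclude that at every $E$

$$\liminf_{n\to\infty}\theta_n=0,\qquad \theta_n:=\max_{D\subset\Lambda_{2n}\setminus\partial\Lambda_{2n}}\mathbb E\big\|g^D_{\partial\Lambda_{2n},\,\Lambda_{n/2}\setminus D}\big\|^{1/2}. \tag{17}$$

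This estimate survives a field that is weak only locally. Suppose $|\phi|\le b$ on $\Lambda_{2n}$. In a suitable gauge, the phases inside this box are $O(nb)$. By (9), setting all other phases to zero costs at most a factor $C_0$. At fixed $n$, the quantity $\theta_n$ is continuous in $E$ and in the remaining phases, by dominated convergence.

Every energy therefore has a neighborhood, a scale $n\ge2$ and a threshold $b>0$ for which $\theta_n\le1/(200C_1)$ in all such fields. For large $|E|$ this bound holds in every field with $n=2$, because $G^D\to0$ as $|E|\to\infty$. By compactness, one value of $b$ and finitely many values of $n$ serve all real energies.

Fix $y$, and let $V(x)\le1$ be the supremum of $\mathbb E\|g^D_{y,\Lambda_{n/2}(x)\setminus D}\|^{1/2}$ over finite $D\not\ni y$. Fewer than 100 blocks $\Lambda_{n/2}(x')$ with $|x'-x|\le3n$ cover $\partial\Lambda_{2n}(x)$. If $|\phi|\le b$ on $\Lambda_{2n}(x)$ and $y$ lies outside this box, (10) gives $V(x)\le\frac12\max V(x')$. Iteration yields a constant $m>0$ such that

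$$\mathbb E|g^D_{yx}|^{1/2}\le Ce^{-m\ell}\quad\text{if }|\phi|\le b\text{ on }\Lambda_\ell(x)\text{ and }|y-x|\ge\ell. \tag{18}$$

This holds for all $E$ and $D$, whatever the field is outside $\Lambda_\ell(x)$.

We now turn to the correlated field (2), for which $|\phi|$ may exceed $b$ on almost the whole plane. Our first task is to bound the size of the regions where it does. We follow the decision-tree method developed for level sets of random fields [13], keeping track of $\lambda_f$. Two published theorems are used.

The first [14] concerns positively associated bond percolation with the symmetries of $\mathbb Z^2$. There is a universal increasing homeomorphism $\Psi$ of $[0,1]$ such that a $6n\times2n$ rectangle is crossed the long way with probability at least $\Psi(q)$, where $q$ is the probability of crossing it the short way.

The second [15] concerns a $\{0,1\}$-valued function of independent variables. If an algorithm computes the function while reading each variable with probability at most $\delta$, then its variance is at most $\delta\sum_i\mathrm{Inf}_i$. Here $\mathrm{Inf}_i$ is the probability that resampling variable $i$ changes the value.

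Let $\psi$ be the field (2) with its kernel truncated to $\Lambda_\rho$. Occupy a bond when $\psi>0$ at both ends. The kernel is nonnegative, so this percolation is positively associated by Harris's inequality. A positive horizontal crossing of a square and a negative vertical crossing are equally likely and mutually exclusive. Each thus has probability at most $1/2$, and the first theorem gives $q\le\Psi^{-1}(1/2)<1$.

A path crossing $\Lambda_{3n}\setminus\Lambda_n$ crosses one of four rectangles the short way. By positive association, there is no such path with probability at least $[1-\Psi^{-1}(1/2)]^4$. Annuli more than $2\rho$ apart are independent. Hence, with a universal $\alpha\in(0,1)$,

$$\mathbb P\big(\Lambda_{\rho+1}\text{ is joined to distance }d\text{ in }\{\psi>0\}\big)\le C(\rho/d)^\alpha. \tag{19}$$

Let $\Sigma\le32h_0$ be the sum of the truncated kernel. For $s\ge0$, let $\pi(s)\le1/2$ be the probability that the origin is joined to distance $R$ in $\{\psi>s\Sigma\}$. To decide this event, choose $j$ uniformly in $\{1,\dots,R\}$ and explore the clusters in $\Lambda_R$ that meet $\{|x|=j\}$. The variable $f_i$ is read only if $\Lambda_{\rho+1}(i)$ meets this contour or is joined to it. Averaging (19) over $j$ gives $\delta\le C(\rho/R)^\alpha$.

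Raising the level to $s\Sigma$ is the same as lowering every $f_i$ by $s$. Since the $f_i$ are uniform, for almost every $s$ the derivative $-\pi'(s)$ is half the sum over $i$ of the probability that changing $f_i$ from $-1$ to $1$ changes the event. It is therefore at least $\frac12\sum_i\mathrm{Inf}_i$. The second theorem gives $-\pi'\ge\pi/(4\delta)$, so that

$$\mathbb P\big(0\text{ is joined to distance }R\text{ in }\{\psi>b/4\}\big)\le\exp\Big[-\frac{cb}{h_0}\Big(\frac R\rho\Big)^{\alpha}\Big]. \tag{20}$$

The same bound holds for $\{\psi<-b/4\}$.

We fix the scales as

$$p=8/\alpha,\qquad R=\lceil(R_0\lambda_f)^p\rceil,\qquad\rho=\lceil R^{1/2}\rceil,\qquad\ell=\lceil15m^{-1}\ln R\rceil.$$

We choose $R_0=R_0(W,\varepsilon)$ large and then $c_*$ small. In particular $h_0\le\lambda_f^2\le R^{\alpha/4}$ and $\ell<R/2$. Because $|f_i|\le1$ and $\rho\ge(R_0\lambda_f)^4$, we also have $|\phi-\psi|\le b/4$ everywhere.

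Call a site $x$ *good* if the following two conditions hold, and *bad* otherwise:

- $\psi$ changes by at most $b/(8\ell)$ across every bond of $\Lambda_{2R}(x)$.
- $x$ is not joined to distance $R$ in either $\{\psi>b/4\}$ or $\{\psi<-b/4\}$.

This property depends only on the $f_i$ in $\Lambda_{3R}(x)$. The change of $\psi$ across a bond is a linear combination of the $f_i$ whose squared coefficients sum to at most $Ch_0^2/\lambda_f^4$. Hoeffding's inequality and (20) give

$$\mathbb P(x\text{ is bad})\le CR^2\exp\Big[-\frac{cb^2\lambda_f^4}{h_0^2\ell^2}\Big]+2e^{-cbR^{\alpha/4}}\le R^{-20}. \tag{21}$$

Condition (3) is used in the last step. Both $\ell$ and $\ln R$ are of order $\ln2\lambda_f$, so a small $c_*$ makes the first exponent exceed any prescribed multiple of $\ln R$.

We can now propagate the decay through the strong field. For a fixed field and target site $y$, put $\Gamma(x,D)=\mathbb E|g^D_{yx}|^{1/2}\le1$. We claim that for $|x-y|\ge20R$,

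$$\Gamma(x,D)\le\beta\,\Gamma(x',D') \tag{22}$$

for some $D'\subset D$ and some $x'\notin D'$ with $|x'-x|\le9R$. The factor $\beta$ depends on which of three cases occurs.

*(a) The site $x$ is good.* If $|\psi(x)|\le b/4$, let $\Lambda=\{x\}$. Otherwise let $\Lambda$ be the cluster of $x$ in $\{\psi>b/4\}$ or $\{\psi<-b/4\}$. In both cases each $v\in\partial\Lambda$ lies in $\Lambda_R(x)$ and equals or neighbors a site with $|\psi|\le b/4$. The gradient bound then gives $|\phi|\le b$ on $\Lambda_\ell(v)$.

Apply (10) to $\Lambda$, bounding the inner factor by 1. This uses only unitarity, and it is all we need to know about the strong-field region. Then apply (10) to each $\Lambda_\ell(v)$ with $v\in\partial\Lambda$, bounding the inner factor by (18). Counting boundary sites gives a total factor at most $CR^2\ell^2e^{-m\ell}$. We may take $\beta=R^{-10}$.

*(b) The site $x$ is bad and $D\cap\Lambda_R(x)=\emptyset$.* Apply (10) to $\Lambda_R(x)$ and use (7) for the inner factor. We may again take $\beta=R^{-10}$.

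*(c) The site $x$ is bad and $D\cap\Lambda_R(x)\ne\emptyset$.* Apply (10) to $\Lambda_{8R}(x)$, bounding the inner factor by 1. We may take $\beta=R^2$, and $D'$ is disjoint from $\Lambda_{8R}(x)$.

Iterate (22) a total of $k=\lfloor|x-y|/20R\rfloor$ times. As in the depleted expansions of Ref. [16], the closed set only shrinks. Any two sites at which case (c) is used are therefore more than $7R$ apart. For a prescribed sequence of sites with this separation, the events that they are bad are independent.

Bound $\Gamma$ by the sum over all admissible sequences of sites, with each step marked as being of type (c) or not. Averaging over the field with (21) gives

$$\mathbb E_f\mathbb E|g^D_{yx}|^{1/2}\le\big[(19R)^2(R^{-10}+R^2R^{-20})\big]^k\le e^{1-|x-y|/\xi},\qquad\xi=20R. \tag{23}$$

This bound is uniform in $D$ and in the real energy $E$.

The theorem follows from (23). For $x\ne y$ we have $T_{yx}=4|g_{yx}|^2\le4|g_{yx}|^{1/2}$. Summing over $x\in\Lambda_L$ and $y\notin\Lambda_{2L}$ gives the conductance bound.

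To obtain (4), note that $g^D_{yx}$ is bounded and analytic in the upper half of the energy plane. Subharmonicity therefore extends (23) to $\operatorname{Im}z>0$. Closing the site $x$ multiplies $G_{yx}$ by $(1-Z_x)/(1-S_{xx}Z_x)$, where $|S_{xx}|\le1$. The moment of order $1/2$ of this factor is bounded by an absolute constant, and the same is true when $y$ is closed. Thus (4) holds for $G^{\Lambda_L}(z)$, uniformly for large $L$. As $L\to\infty$, these operators are bounded by $1/\operatorname{Im}z$ and converge strongly to $(H-z)^{-1}$. This proves (4).

Finally, we use the standard fractional-moment criterion at fixed field [9]. It applies to independent potentials with a bounded density and a finite moment of order $1/2$. It bounds the mean eigenfunction correlator on a bounded interval $\mathcal I$ by a constant times

$$\Big(\liminf_{\nu\downarrow0}\int_{\mathcal I}\mathbb E\,|\langle y|(H-E-i\nu)^{-1}|x\rangle|^{1/2}\,dE\Big)^{2/3}.$$

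By (4) and the inequalities of Jensen and Fatou, the correlator averaged over the field decays exponentially. This implies pure point spectrum with exponentially decaying eigenfunctions [9], together with

$$\mathbb E_f\mathbb E\,\sup_t\big|\langle y|e^{-itH}1_{\mathcal I}(H)|x\rangle\big|\le C_{\mathcal I}\,e^{-2|x-y|/3\xi}.$$

The proof is complete.

Spatial correlations thus play the opposite role to the one proposed in Ref. [2]. At fixed $W$ and $\varepsilon$, and at either fixed $h_0$ or fixed rms flux, increasing $\lambda_f$ always leads to an insulator at every energy. Smoothness makes the weak-field strips wider than the zero-field localization length, so no state can travel far along a zero line. The sign symmetry of the field places those lines at the percolation threshold, so thickening them slightly is enough to enclose all the strong-field regions. Since the bound on $\xi$ grows with $\lambda_f$, this is compatible with samples of fixed size looking more metallic as the field becomes smoother.

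The result has two limitations. First, the proof requires $\varepsilon>0$, and its constants are not uniform as $\varepsilon\to0$, so the purely uniform potential is not covered. Second, $c_*$ comes from a compactness argument and is not explicit. We therefore cannot decide the particular point $\lambda_f=5$, $h_0=1$ simulated in Ref. [2], or the case of strong uncorrelated flux.

In conclusion, for arbitrarily weak site disorder with a Lorentzian component, the spatially correlated RMF (2) has no metallic phase once it varies slowly enough, however strong it is. All states are exponentially localized, the localization length is at most a power of the correlation length, and the conductance scales to zero at every Fermi energy.

**References**

[1] B. I. Halperin, P. A. Lee and N. Read, Phys. Rev. B **47**, 7312 (1993).

[2] D. N. Sheng and Z. Y. Weng, arXiv:cond-mat/9901019.

[3] H. K. Nguyen, arXiv:cond-mat/0202130.

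[4] H. Potempa and L. Schweitzer, arXiv:cond-mat/9908122.

[5] A. G. Aronov, A. D. Mirlin and P. Wölfle, Phys. Rev. B **49**, 16609 (1994).

[6] D. K. K. Lee and J. T. Chalker, Phys. Rev. Lett. **72**, 1510 (1994).

[7] S.-C. Zhang and D. P. Arovas, Phys. Rev. Lett. **72**, 1886 (1994).

[8] F. Klopp, S. Nakamura, F. Nakano and Y. Nomura, Ann. Henri Poincaré **4**, 795 (2003); L. Erdős and D. Hasler, Commun. Math. Phys. **309**, 507 (2012).

[9] M. Aizenman and S. Molchanov, Commun. Math. Phys. **157**, 245 (1993); M. Aizenman and S. Warzel, *Random Operators* (AMS, 2015), Chap. 7.

[10] OpenAI, *Pure-Point Spectrum for the Two-Dimensional Anderson Model at Every Positive Disorder*, preprint (September 23, 2026), github.com/openai/math.

[11] C. Sabot, arXiv:2611.27863.

[12] M. Aizenman, A. Elgart, S. Naboko, J. H. Schenker and G. Stolz, Invent. Math. **163**, 343 (2006).

[13] S. Muirhead and H. Vanneuville, arXiv:1806.11545; R. Lachièze-Rey and S. Muirhead, arXiv:1910.14504. The exploration from a random contour is from H. Duminil-Copin, A. Raoufi and V. Tassion, Ann. of Math. **189**, 75 (2019).

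[14] L. Köhler-Schindler and V. Tassion, arXiv:2011.04618, Theorem 1.

[15] R. O'Donnell, M. Saks, O. Schramm and R. Servedio, Proc. 46th IEEE FOCS, 31 (2005). For general product spaces see Muirhead and Vanneuville [13], Theorem 2.1.

[16] M. Aizenman, J. H. Schenker, R. M. Friedrich and D. Hundertmark, Commun. Math. Phys. **224**, 219 (2001).
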